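\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cR}{{\cal R}}
\newcommand{\cH}{{\cal H}}
\newcommand{\cK}{{\cal K}}
\newcommand{\cF}{{\cal F}}
\newcommand{\cL}{{\cal L}}
\newcommand{\lra}{\leftrightarrow}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Var}{Var}
\newcommand{\pf}[1]{\noindent{\bf Proof of #1.}}
\newcommand{\done}{\ \fbox{}\medskip}

\begin{document}

\title{\LARGE {\bf Ising Block Spins and the \\ Critical Fixed Point of the Majority Rule}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the iterates of the majority rule renormalization group
transformation, applied to the $d=2$ critical Ising model, converge to a
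nontrivial fixed point, for every sufficiently large block size. The fixed
point has correlation exponent $\eta=1/4$, its scaling limit is the Ising
magnetization field, and it has an unstable magnetic direction with multiplier
$b^{15/8}$, where $b$ is the block side. The same holds for Kadanoff's
transformations. The proof assigns to each FK (Fortuin-Kasteleyn) cluster an
area as seen by a block spin, and shows that on large scales this is a
multiple of the ordinary area.
\end{abstract}

\section{Introduction} \label{sec-intro}

The majority rule is the standard example of a real-space renormalization
group transformation. One cuts the lattice into $b\times b$ blocks, replaces
each block by a single spin with the sign of the majority, and repeats. In the
picture of Kadanoff and Wilson~\cite{kadanoff,wilson}, the critical Ising
model is driven by this procedure to a nontrivial fixed point, from which the
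critical exponents can be read off. That assumption underlies the calculations
of Niemeijer and van Leeuwen~\cite{nvl} and the Monte Carlo renormalization
group~\cite{swendsen}; see~\cite{ak} for a recent numerical test. In this paper
we prove it, as a statement about probability measures, for $d=2$ and all
sufficiently large~$b$.

Rigorous work on these transformations has mostly concerned a single step or
the trivial fixed points. Griffiths and Pearce~\cite{gp} and van Enter,
Fern\'andez and Sokal~\cite{efs} found that one step, though always defined on
measures, need not be defined on Hamiltonians. Positive results about one step
near the critical point are due to Kennedy~\cite{kennedy} and to Haller and
Kennedy~\cite{hk}. Arz~\cite{arz} recently proved convergence to the trivial
fixed points, away from criticality, for a class of $2\times2$ rules. For
tensor network maps, the trivial fixed points were treated rigorously by Kennedy
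and Rychkov~\cite{kr1,kr2} and the critical one numerically in~\cite{ekr}; an
operator-algebraic scheme is analyzed in~\cite{os}. At criticality, the
convergence of \emph{linear} block averages follows from the construction of
the magnetization field by Camia, Garban and Newman~\cite{cgn1}. Those averages
are real-valued, and the exponent $15/8$ has to be put in by hand. The majority
rule is nonlinear and contains no exponent. As far as we know, it had not been
shown for any $b\ge2$ that its iterates converge at criticality, or even that
they stay away from the trivial fixed points.

The difficulty is that a majority of majorities is a very discontinuous
function of the original spins. A vote in a critical block is decisive with
probability of order $b^{-15/8}$, and there are $b^2$ votes. So a small error
in the votes may be amplified by $b^{1/8}$ at every step.

We get around this with an idea of Camia and Newman~\cite{cn}. They wrote the
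magnetization as a sum over FK clusters of independent random signs times
cluster areas, and showed by a second moment estimate that small clusters do
not contribute. We do the same for an \emph{arbitrary} odd function $f$ of the
spins in a block. Such a function gives each cluster a generalized area, and
for a cluster that reaches far from the block this is on average a fixed
multiple of the true area. As a result, a sum of many translates of $f$ is a
multiple of the magnetization, up to a smaller error. Now a change in the
votes matters only at a tie, and at a tie the magnetization nearly vanishes.
The leading term therefore drops out, and the amplification $b^{1/8}$ turns
into a contraction $b^{-\gamma}$.

In the next section we define the transformations, state the results and list
the known facts that we use. Section~\ref{sec-area} is about generalized
areas. In Section~\ref{sec-contraction} we prove the contraction estimate and
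deduce the theorems. Section~\ref{sec-discussion} describes the basin of
attraction and some questions that remain open. We stress that our threshold
for $b$ is not explicit, so that $2\times2$ and $3\times3$ blocks are not
covered.

\section{Block Spin Fixed Point} \label{sec-results}

Let $\sigma=(\sigma_z)_{z\in\Z^2}$ have the law $\mu_c$ of the nearest neighbor
Ising model at its critical temperature, in zero field. For $\ell\geq1$ and
$x\in\Z^2$, let $B_\ell(x)=\ell x+\{0,\dots,\ell-1\}^2$ and $B_\ell=B_\ell(0)$.
Fix an integer $b\geq 2$ and a symmetric real random variable $\zeta$ with
\begin{equation} \label{eq-zeta}
P(\zeta\in\Z)=0, \qquad E|\zeta|\leq b .
\end{equation}
Given $s\in\{\pm1\}^{\Z^2}$ and independent copies $\zeta_x$ of $\zeta$, put
\begin{equation} \label{eq-rule}
s'_x=\sgn\Big(\sum_{y\in B_b(x)}s_y-\zeta_x\Big).
\end{equation}
We denote by $\cR$ the weakly continuous map that takes the law of $s$ to the
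law of $s'$. The choice $\zeta=\pm1/2$ is the \emph{majority rule}, with ties
broken by a fair coin if $b$ is even. A logistic $\zeta$ gives \emph{Kadanoff's
transformation}, in which $s'_x$ has probability proportional to
$\exp(p\,s'_x\sum_{y\in B_b(x)} s_y)$; condition~(\ref{eq-zeta}) holds for
$p\geq1/b$. We write $s^{(n)}$ for the result of $n$ steps started from
$s^{(0)}=\sigma$.

The rescaled block magnetizations are
\[
X_L(x)=L^{-15/8}\sum_{z\in B_L(x)}\sigma_z, \qquad X_L=X_L(0).
\]
It is known~\cite{wu,chi} that, for some $C_\sigma>0$,
\begin{equation} \label{eq-wu}
E(\sigma_0\sigma_z)\sim C_\sigma|z|^{-1/4} \quad\text{as } |z|\to\infty .
\end{equation}
By~\cite{cgn1}, the family $(X_L(x))_{x\in\Z^2}$ converges in law as
$L\to\infty$ to $(\Phi_x)_{x\in\Z^2}$, where $\Phi_x$ is the continuum
magnetization field tested against the square $x+[0,1)^2$. (One passes from
smooth test functions to squares by an $L_2$ approximation,
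using~(\ref{eq-wu}).) Let $\nu$ be the law of $(\sgn\Phi_x)_{x\in\Z^2}$.

\begin{theorem} \label{thm-main}
There are $b_0<\infty$ and $\gamma>0$ such that, for every $b\geq b_0$ and
every $\zeta$ satisfying~(\ref{eq-zeta}), $\cR^n\mu_c$ converges weakly to a
measure $\mu_*$ with $\cR\mu_*=\mu_*$. Moreover, for some $\alpha_*>0$:
\begin{itemize}
\item[(a)] $\mu_*(s_0s_x)=C_\sigma\alpha_*^2\,|x|^{-1/4}\,(1+O(|x|^{-\gamma}))$
as $|x|\to\infty$.
\item[(b)] Under $\mu_*$, the family $(r^{-15/8}\sum_{y\in B_r(x)}s_y)_x$
converges in law to $(\alpha_*\Phi_x)_x$ as $r\to\infty$.
\item[(c)] For finite $D\subset\Z^2$ and $k\geq1$, the expectations of
$\prod_{x\in D}s_x$ under $\mu_*$ and under $\cR^k\nu$ differ by at most
$|D|\,2^{2-k}$.
\end{itemize}
\end{theorem}

Part (a) shows that $\mu_*$ is not a mixture of the zero and infinite
temperature fixed points, and part (b) that it is in the Ising universality
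class. The second theorem identifies the magnetic direction. Let $\mu_{c,H}$ be
the Gibbs measure at the critical temperature with the additional Boltzmann
factor $\exp(H\sum_z\sigma_z)$.

\begin{theorem} \label{thm-field}
For $b$ and $\zeta$ as above and every real $\lambda$, the weak limit
$\mu_*^\lambda=\lim_{n\to\infty}\cR^n\mu_{c,\lambda b^{-15n/8}}$ exists, and
\[
\cR\mu_*^\lambda=\mu_*^{\,b^{15/8}\lambda}.
\]
One has $\mu_*^\lambda\to\mu_*$ as $\lambda\to0$, and
$\mu_*^\lambda\neq\mu_*$ for $\lambda\neq0$.
\end{theorem}

We now fix the remaining notation. Let $\Lambda_r=[-r,r]^2\cap\Z^2$ and
$\Lambda_r(z)=z+\Lambda_r$. For finite $V\subset\Z^2$, $\partial V$ is the set
of sites of $V$ with a neighbor outside $V$, the interior of $V$ is
$V\setminus\partial V$, and the edges of $V$ are those with both endpoints in
$V$. We write $P^\tau_V$ and $E^\tau_V$ for the critical Ising model in $V$
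with the spins on $\partial V$ fixed to $\tau$. A function of the spins is
\emph{odd} if $f(-\sigma)=-f(\sigma)$, and $\|f\|$ is its supremum norm. Unless
stated otherwise, $c$ and $C$ are positive constants that may change from line
to line. They never depend on $b$, $\zeta$, the length scales or the boundary
conditions.

Let $\phi^\xi_V$ be the critical FK-Ising measure in $V$ with boundary
condition $\xi$, a partition of $\partial V$. The superscripts $0$ and $1$ mean
free and wired, and $\phi$ is the full plane measure. We use the FKG
inequality, the domain Markov property, the comparison between boundary
conditions and the Edwards-Sokal coupling, for which see~\cite{grimmett}. Under
$P^\tau_V$, the edges have the law $\phi^1_V$ conditioned on the decreasing
event that no open path joins boundary sites of opposite signs. In particular
they are dominated by $\phi^1_V$. Clusters touching $\partial V$ take their
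signs from $\tau$, and the others get independent fair signs.

We also need three standard consequences of the crossing estimates of
Duminil-Copin, Hongler and Nolin~\cite{dhn}; see also~\cite{dm}.
\begin{itemize}
\item[(F1)] For $1\leq r\leq R$,
$\phi^1_{\Lambda_R}(\Lambda_r\lra\partial\Lambda_R)\leq C(r/R)^{1/8}$ and
$\phi(0\lra\partial\Lambda_R)\geq cR^{-1/8}$.
\item[(F2)] Condition on all edges other than those of $\Lambda_{2r}$ that are
not edges of $\Lambda_r$. Then with probability at least $c$ there is an open
circuit in $\Lambda_{2r}\setminus\Lambda_r$ surrounding $\Lambda_r$. Also, with
probability at least $c$ no open path joins $\Lambda_r$ to
$\partial\Lambda_{2r}$.
\item[(F3)] If $W\geq0$ depends only on the edges of $\Lambda_r$ and
$V\supset\Lambda_{2r}$, then $\phi^\xi_V(W)\geq c\,\phi(W)$ for all $\xi$.
\end{itemize}

\section{Area of a Local Observable} \label{sec-area}

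Let $\omega$ be the FK configuration and $\eta_{\cal C}$ the sign of the
cluster ${\cal C}$. For an odd local function $f$, define
\[
\hat f({\cal C})=E(f\,\eta_{\cal C}\mid\omega).
\]
If $f=\sum_{z\in B}\sigma_z$, this is the area $|{\cal C}\cap B|$ used
in~\cite{cn}. In general we think of it as the area of ${\cal C}$ as seen by
$f$. Since $E(f\mid\omega)=0$, it is also the conditional mean of $f$ given
$\omega$ and $\eta_{\cal C}=+1$. We begin with the observation that only
clusters leaving the support of $f$ can give it a nonzero mean.

\begin{lemma} \label{lem-arm}
If $f$ is an odd function of the spins in $\Lambda_r$ and $1\leq r\leq R$, then
$|E^\tau_{\Lambda_R}f|\leq C(r/R)^{1/8}\|f\|$ for all $\tau$.
\end{lemma}

\pf{Lemma~\ref{lem-arm}}
If no cluster joins $\Lambda_r$ to $\partial\Lambda_R$, we may flip all the
clusters that meet $\Lambda_r$, and so $f$ has conditional mean zero. Now use
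domination by the wired measure and (F1). \done

The next proposition says that the leading term in this bound is the same for
all $f$, up to a scalar factor.

\begin{proposition} \label{prop-area}
For every odd local function $f$, the limit
\[
a(f)=\lim_{|y|\to\infty}E(f\sigma_y)/E(\sigma_0\sigma_y)
\]
exists and is unchanged when $f$ is translated. There is $\gamma\in(0,1/16]$
such that, if $f$ depends only on the spins in $\Lambda_r$ and
$1\leq r\leq R$, then $|a(f)|\leq Cr^{1/8}\|f\|$ and, for all $\tau$,
\begin{equation} \label{eq-ope}
\big|E^\tau_{\Lambda_R}\big(f-a(f)\sigma_0\big)\big|
\leq C\,(r/R)^{1/8+\gamma}\,\|f\| .
\end{equation}
\end{proposition}

For a fixed lattice observable, much finer information is available from
discrete complex analysis~\cite{ghp}. What we need is uniformity in $r$, $f$
and $\tau$, since $f$ will be an $n$-fold iterated majority. The circuit
argument in Step~2 below is adapted from Kesten's construction of the incipient
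infinite cluster~\cite{kesten} and from the couplings of Garban, Pete and
Schramm~\cite{gps}, which were applied to FK areas in~\cite{cgn1}.
\medskip

\pf{Proposition~\ref{prop-area}}
For $\rho\geq r$, a \emph{state} at scale $\rho$ is a pair $(\xi,A)$, where
$\xi$ is a partition of $\partial\Lambda_\rho$ and $A$ is either a class of
$\xi$ or empty. Sample $\omega$ from $\phi^\xi_{\Lambda_\rho}$, and form
clusters using both $\omega$ and the wiring $\xi$. Give the cluster containing
$A$ the sign $+1$ and the others independent fair signs. Let
$u_\rho(f;\xi,A)$ be the resulting mean of $f$; it is the mean generalized area
of the marked cluster. It vanishes if $A$ is empty. If $A$ is not empty,
$u_\rho(\sigma_0;\xi,A)=\phi^\xi_{\Lambda_\rho}(0\lra A)>0$. Let $I_\rho$ be
the smallest interval that contains the ratios $u_\rho(f)/u_\rho(\sigma_0)$ of
all states with $A$ nonempty.

A state $(\xi,A)$ at a larger scale $\rho'$ and the edges not in $\Lambda_\rho$
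induce a state $(\xi',A')$ at scale $\rho$, where $A'$ consists of the sites of
$\partial\Lambda_\rho$ joined to $A$ from outside. By the Markov property,
$u_{\rho'}(f;\xi,A)$ is the average of $u_\rho(f;\xi',A')$, and likewise for
$\sigma_0$. Hence $I_{\rho'}\subset I_\rho$. Marking the cluster of a site
$y\notin\Lambda_\rho$ in the full plane, we see in the same way that
\begin{equation} \label{eq-ratio}
E(f\sigma_y)/E(\sigma_0\sigma_y)\in I_\rho .
\end{equation}

{\it Step 1: the first interval.\/} At scale $4r$ we have
$|u_{4r}(f)|\leq\|f\|\,\phi^\xi_{\Lambda_{4r}}(A\lra\Lambda_r)$. The event
$0\lra A$ occurs if $A\lra\Lambda_r$, $0\lra\partial\Lambda_{2r}$, and an open
circuit in $\Lambda_{2r}\setminus\Lambda_r$ surrounds $\Lambda_r$. By FKG and
(F1)--(F3), $u_{4r}(\sigma_0)\geq
cr^{-1/8}\phi^\xi_{\Lambda_{4r}}(A\lra\Lambda_r)$. So all points of $I_{4r}$
have absolute value at most $Cr^{1/8}\|f\|$.

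{\it Step 2: the intervals shrink.\/} Let $O$ be the event that an open circuit
in $\Lambda_{2\rho}\setminus\Lambda_\rho$ surrounds $\Lambda_\rho$, and let
$\Gamma$ be the innermost one. On $O$, the induced partition $\xi'$ of
$\partial\Lambda_\rho$ is determined by the edges on and inside $\Gamma$. So is
its class $A_\Gamma$, possibly empty, of sites joined to $\Gamma$. For an odd
function $g$ of the spins in $\Lambda_\rho$, put
\[
W_g={\bf 1}_O\,u_\rho(g;\xi',A_\Gamma), \qquad \cL(g)=\phi(W_g).
\]
Then $\cL$ is linear, and by FKG, (F1) and (F2),
$\cL(\sigma_0)=\phi(O,\,0\lra\Gamma)\geq c\rho^{-1/8}$.

Suppose that $u_\rho(g)\geq0$ in every state. Take a state $(\xi,A)$ at scale
$4\rho$ with $A$ nonempty, and write $\psi=\phi^\xi_{\Lambda_{4\rho}}$. On
$O\cap\{A\lra\Gamma\}$ the induced mark is $A_\Gamma$, so that
$u_{4\rho}(g)\geq\psi(W_g{\bf 1}_{A\lra\Gamma})$. Given $\Gamma$ and the edges
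inside it, the remaining edges have a wired boundary condition on $\Gamma$, and
so they dominate their marginal under $\psi$. The conditional probability of
$A\lra\Gamma$ is therefore at least $\psi(A\lra\Lambda_\rho)$. By (F3),
\[
u_{4\rho}(g)\geq\psi(W_g)\,\psi(A\lra\Lambda_\rho)
\geq c\,\cL(g)\,\psi(A\lra\Lambda_\rho).
\]
On the other hand, conditioning on the edges not in $\Lambda_\rho$ and using
(F1),
\[
u_{4\rho}(\sigma_0)\leq C\rho^{-1/8}\psi(A\lra\Lambda_\rho)
\leq C\cL(\sigma_0)\,\psi(A\lra\Lambda_\rho).
\]
Thus $u_{4\rho}(g)/u_{4\rho}(\sigma_0)\geq c_1\cL(g)/\cL(\sigma_0)$ for a
constant $c_1\in(0,1)$. If $I_\rho=[m,M]$, we can apply this to
$g=f-m\sigma_0$ and to $g=M\sigma_0-f$. The two values of
$\cL(g)/\cL(\sigma_0)$ add up to $M-m$, so $|I_{4\rho}|\leq(1-c_1)|I_\rho|$.

It follows that the intervals shrink to a point, which is $a(f)$
by~(\ref{eq-ratio}). Translation invariance follows from~(\ref{eq-wu}), and the
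bound on $a(f)$ from Step~1. Put $f^\circ=f-a(f)\sigma_0$. Since
$u_\rho(\sigma_0)\leq C\rho^{-1/8}$, there is $\gamma_0\in(0,1/8]$ such that in
every state
\begin{equation} \label{eq-onemark}
|u_\rho(f^\circ)|\leq C(r/\rho)^{1/8+\gamma_0}\|f\| \qquad (\rho\geq4r).
\end{equation}

{\it Step 3: general boundary spins.\/} By Lemma~\ref{lem-arm}, applied to $f$
and to $\sigma_0$,
\begin{equation} \label{eq-crude}
|E^{\tau'}_{\Lambda_\rho}f^\circ|\leq C(r/\rho)^{1/8}\|f\|
\quad\text{for all $\tau'$ and all } \rho\geq r.
\end{equation}
This proves~(\ref{eq-ope}) when $R<16r$. Otherwise take
$\rho=\lceil\sqrt{rR}\,\rceil$. Under $P^\tau_{\Lambda_R}$, let $G^\pm$ be the
event that $\Lambda_\rho$ is joined to a boundary site of sign $\pm$. Each has
probability at most
$\pi=\phi^1_{\Lambda_R}(\Lambda_\rho\lra\partial\Lambda_R)$. Given the set of
sites joined to the plus part of the boundary, the edges of its complement have
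the law $\phi^1_{\Lambda_R}$ conditioned on all edges touching that set being
closed. Hence $G^+\cap G^-$ has probability at most $\pi^2$.

Now condition on the edges not in $\Lambda_\rho$. If neither event occurs,
$f^\circ$ has mean zero. If exactly one occurs, its mean is
$\pm u_\rho(f^\circ)$ in some state. If both occur, we condition further on the
spins of $\partial\Lambda_\rho$ and use~(\ref{eq-crude}). Together
with~(\ref{eq-onemark}) and (F1), this gives
\[
|E^\tau_{\Lambda_R}f^\circ|\leq
C\|f\|\Big[(\rho/R)^{1/8}(r/\rho)^{1/8+\gamma_0}+(\rho/R)^{1/4}(r/\rho)^{1/8}\Big],
\]
which is~(\ref{eq-ope}) with $\gamma=\gamma_0/2$. \done

The following lemma collects the bounds on the ordinary magnetization that we
will use. All of them are uniform in the boundary spins.

\begin{lemma} \label{lem-mag}
The following hold under $P^\tau_{B_L}$, uniformly in $\tau$.
\begin{itemize}
\item[(i)] $E^\tau_{B_L}X_L^4\leq C$ for all $L$.
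\item[(ii)] $\Var X_L\geq c$ for all large $L$.
\item[(iii)] $\lim_{\varepsilon\to0}\limsup_{L\to\infty}\sup_\tau
P^\tau_{B_L}(|X_L|\leq\varepsilon)=0$.
\item[(iv)] Given $\varepsilon,K>0$, there is $c(\varepsilon,K)>0$ such that
$P^\tau_{B_L}(|X_L-t|\leq\varepsilon)\geq c(\varepsilon,K)$ for all large $L$
and all $|t|\leq K$.
\end{itemize}
\end{lemma}

\pf{Lemma~\ref{lem-mag}}
(i) Given $z_1,\dots,z_4\in B_L$, let $k_i$ be the largest $k\geq1$ with
$\Lambda_k(z_i)\subset B_L$ and $2k<\min_{j\neq i}|z_i-z_j|_\infty$, or $k_i=0$
if there is none. Condition on the spins outside the interiors of the boxes
$\Lambda_{k_i}(z_i)$ with $k_i\ge1$. These boxes are disjoint, so by
Lemma~\ref{lem-arm},
\[
|E^\tau_{B_L}(\sigma_{z_1}\cdots\sigma_{z_4})|\leq C\prod_i(1+k_i)^{-1/8}
\leq C\sum_i(1+k_i)^{-1/2}.
\]
The sum of the right side over $z_1,\dots,z_4$ is at most $CL^{15/2}$.

(ii) Let $V$ be the set of sites not joined to $\partial B_L$. Conditioning on
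$\omega$, as in~\cite{cn}, gives
$\Var X_L\geq L^{-15/4}E^\tau_{B_L}\sum_{{\cal C}\subset V}|{\cal C}|^2$. Given
$V$, the edges of $V$ have law $\phi^0_V$. Move the origin to the center of
$B_L$ and let $r=\lfloor L/40\rfloor$. By domination and (F2),
$V\supset\Lambda_{8r}$ with probability at least $c$. Two sites
$z,w\in\Lambda_r$ are joined if $z\lra\partial\Lambda_{3r}(z)$,
$w\lra\partial\Lambda_{3r}(w)$ and an open circuit in
$\Lambda_{2r}\setminus\Lambda_r$ surrounds $\Lambda_r$. By FKG and (F1)--(F3),
this has $\phi^0_V$-probability at least $cr^{-1/4}$ when
$V\supset\Lambda_{8r}$. Summing over $z$ and $w$ proves (ii).

(iii) and (iv). Fix $k$ and let $L$ be large. Place in $B_L$ a family of $k^2$
disjoint squares of side $L'=\lfloor L/k\rfloor$, and condition on the spins
outside their interiors. Then $X_L=m+\sum_jZ_j$, where $m$ is the conditional
mean and the $Z_j$ are independent and centered. Put $u=(L'/L)^{15/8}$, which
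lies between $(2k)^{-15/8}$ and $k^{-15/8}$. By (i) and (ii), $Z_j/u$ has
variance at least $c$ and fourth moment at most $C$. Hence its positive and
negative parts have mean at least $c$. By the Paley-Zygmund and Chebyshev
inequalities there are constants $c_2,C_2$ such that, for both signs,
\[
P(c_2u\leq\pm Z_j\leq C_2u)\geq c_2 .
\]
The Kolmogorov-Rogozin inequality~\cite{petrov} now shows that $X_L$ falls in a
given interval of length $c_2u$ with probability at most $C/k$. This proves
(iii).

By (i), there is a constant $K_0$ such that $|m|\leq K_0$ with probability at
least $1/2$. Choose $k$ so large that $C_2u\leq\varepsilon$ and
$c_2k^2u>K+K_0$; this is possible because $15/8<2$. Add the $Z_j$ to $m$ one at
a time. With probability at least $c_2^{k^2}$, every step points toward $t$ and
has length between $c_2u$ and $C_2u$. If so, and if $|m|\le K_0$, the partial
sums come within $C_2u$ of $t$ and stay there. This proves (iv). \done

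From now on we measure areas in the units of a block. For an odd function $f$
of the spins in $B_\ell$, let $f_x$ be its translate to $B_\ell(x)$, and put
\[
\alpha(f)=\ell^{-1/8}a(f).
\]
Then $\alpha$ is linear, $|\alpha(f)|\leq C\|f\|$ and $\alpha(X_\ell)=1$. Also,
$\alpha(f)$ does not change if $f$ is replaced by its conditional mean given
the spins on $\partial B_\ell$. The next proposition says that a sum of
translates of $f$ is, to leading order, $\alpha(f)$ times the signed sum of
ordinary cluster areas.

\begin{proposition} \label{prop-sum}
Let $f$ be an odd function of the spins in $B_\ell$, and let
$e_x=f_x-\alpha(f)X_\ell(x)$. For all $r\geq1$, $D\subset B_r$ and $\tau$,
\begin{equation} \label{eq-sum}
E^\tau_{B_{r\ell}}\Big(\sum_{x\in D}e_x\Big)^2\leq C\|f\|^2\,r^{15/4-2\gamma}.
\end{equation}
In the full plane, for $x\neq0$,
\begin{equation} \label{eq-pair}
|E(e_0e_x)|\leq C\|f\|^2|x|^{-1/4-2\gamma}, \qquad
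|E(e_0X_\ell(x))|+|E(X_\ell\, e_x)|\leq C\|f\|\,|x|^{-1/4-\gamma}.
\end{equation}
\end{proposition}

\pf{Proposition~\ref{prop-sum}}
Let $U_k(x)$ be the union of the blocks $B_\ell(y)$ with $|y-x|_\infty\leq k$,
and let $\cF_k(x)$ be generated by the spins outside its interior. Let $\bar X$
be the conditional mean of $X_\ell$ given the spins on $\partial B_\ell$. It is
odd, $\|\bar X\|\leq C$ by Lemma~\ref{lem-mag}(i), and
$a(f-\alpha(f)\bar X)=0$. For $k\geq1$ we have
$B_\ell(x)\subset\Lambda_\ell(\ell x)\subset\Lambda_{k\ell}(\ell x)\subset
U_k(x)$. So Proposition~\ref{prop-area} and Lemma~\ref{lem-arm} give
\[
|E(e_x\mid\cF_k(x))|\leq C\|f\|(1+k)^{-1/8-\gamma}, \qquad
|E(X_\ell(x)\mid\cF_k(x))|\leq C(1+k)^{-1/8}.
\]
These bounds also hold for $k=0$. Disjoint sets $U_k(x)$ and $U_{k'}(y)$ are
conditionally independent given the spins outside their interiors. This
proves~(\ref{eq-pair}).

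For~(\ref{eq-sum}), take $x\neq y$ in $B_r$. Let $k_x$ be the largest $k$ with
$U_k(x)\subset B_{r\ell}$ and $2k<|x-y|_\infty$, and define $k_y$ likewise.
Then
\[
|E^\tau_{B_{r\ell}}(e_xe_y)|\leq
C\|f\|^2\big[(1+k_x)^{-1/4-2\gamma}+(1+k_y)^{-1/4-2\gamma}\big].
\]
Since $1/4+2\gamma<1$, the sum over $x\neq y$ is at most
$C\|f\|^2r^{15/4-2\gamma}$. The diagonal terms contribute at most
$C\|f\|^2r^2$, by Lemma~\ref{lem-mag}(i). \done

We end this section by showing that the sign of the magnetization sees a
positive area and is not determined by the boundary spins. We set $\sgn0=0$.

\begin{lemma} \label{lem-sign}
There are $\alpha_0,v_0\in(0,1/2)$ such that, for all large $L$ and all $\tau$,
\[
\alpha(\sgn X_L)\geq2\alpha_0, \qquad |E^\tau_{B_L}\sgn X_L|\leq1-2v_0 .
\]
\end{lemma}

\pf{Lemma~\ref{lem-sign}}
The second bound follows from Lemma~\ref{lem-mag}(iv) with $t=\pm1$ and
$\varepsilon=1/2$. For the first, let $f=\sgn X_L$ and $y\notin\Lambda_{2L}$.
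Since $f$ is increasing and the cluster signs are independent,
$E(f\sigma_y\mid\omega)\geq0$. Let $G$ be the event that an open circuit in
$\Lambda_{2L}\setminus\Lambda_L$ surrounds $\Lambda_L$ and that the outermost
one is joined to $y$. Condition on that circuit, its sign and the edges outside
it. Monotonicity in the domain then gives
$E(f\sigma_y)\geq\phi(G)E^+_{\Lambda_{2L}}f$. By FKG, (F2) and (F1),
\[
\phi(G)\geq c\,\phi(y\lra\Lambda_L)\geq cL^{1/8}\phi(y\lra0).
\]
Hence $\alpha(f)\geq cE^+_{\Lambda_{2L}}f$, and it remains to bound this
expectation from below.

Let $Q=B_{\lfloor L/2\rfloor}$. Couple $\sigma^+\geq\sigma^-$, with laws
$P^\pm_{\Lambda_{2L}}$, by sampling both monotonically, first outside the
interior of $Q$ and then inside. Write $X^\pm$ for the two values of $X_L$, and
$Y^\pm$ for the contributions to them from $B_L\setminus Q$. By (F1),
$E(Y^+-Y^-)\geq c$, and by Lemma~\ref{lem-mag}(i), $E(Y^\pm)^2\leq C$. So there
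are constants $\varepsilon,K>0$ such that, with probability at least $c$,
$Y^+-Y^-\geq4\varepsilon$ and $|Y^-|\leq K$. Given the first stage, $\sigma^-$
in $Q$ has a law of the form $P^\tau_Q$. By Lemma~\ref{lem-mag}(iv), on the
event just described we have $X^-\in[-3\varepsilon,-\varepsilon]$ with
conditional probability at least $c$. In that case
$X^+\geq X^-+4\varepsilon>0$. Therefore
$2E^+_{\Lambda_{2L}}f=E(\sgn X^+-\sgn X^-)\geq c$. \done

\section{Contraction} \label{sec-contraction}

Rather than follow the law of the block spins, we follow the mean of one block
spin as a function of the original spins on the boundary of its block. Let
$\cH_\ell$ be the set of odd functions of the spins in $B_\ell$ with values in
$[-1,1]$. For $h\in\cH_\ell$, the \emph{votes} of $h$ are $(\pm1)$-valued
variables $v_x$ that, given $\sigma$, are independent with means $h_x(\sigma)$.
Define
\[
(Th)(\tau)=E^\tau_{B_{b\ell}}\sgn\Big(\sum_{x\in B_b}v_x-\zeta\Big),
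\]
where the expectation is also over the votes and an independent $\zeta$. This
is an odd function of the spins on $\partial B_{b\ell}$, so that
$Th\in\cH_{b\ell}$.

\begin{lemma} \label{lem-consistent}
Apply the rule~(\ref{eq-rule}) $k\geq1$ times to the votes of $h\in\cH_\ell$.
Given the spins $\sigma$ on the boundaries of all blocks of side $b^k\ell$, the
resulting variables are independent with means $(T^kh)_x$.
\end{lemma}

\pf{Lemma~\ref{lem-consistent}}
Each resulting variable depends only on the spins in its own block and on its
own auxiliary randomness. Independence thus follows from the Markov property.
For $k=1$ the mean is $Th$ by definition. If the claim holds for $k$, then the
variables at level $k$ and the boundary spins at level $k$ have the same joint
law as the votes of $T^kh$ and those spins. The boundaries at level $k+1$ are
contained in those at level $k$, so the claim holds for $k+1$. \done

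In particular, put $h_n=T^n\sigma_0$, where $\sigma_0\in\cH_1$. Then $h_n$ is
the conditional mean of $s^{(n)}_0$ given the spins on $\partial B_{b^n}$, and
for finite $D$,
\begin{equation} \label{eq-corr}
E\prod_{x\in D}s^{(n)}_x=E\prod_{x\in D}(h_n)_x .
\end{equation}
With $\alpha_0$ and $v_0$ from Lemma~\ref{lem-sign}, define the convex set
\[
\cK_\ell=\{h\in\cH_\ell:\ \alpha(h)\geq\alpha_0,\ \|h\|\leq1-v_0\}.
\]

\begin{proposition} \label{prop-contract}
For all large $b$, all $\zeta$ satisfying~(\ref{eq-zeta}) and all $\ell\geq1$:
\begin{itemize}
\item[(i)] If $h\in\cH_\ell$ and $\alpha(h)\geq\alpha_0$, then
$Th\in\cK_{b\ell}$.
\item[(ii)] If $h,\tilde h\in\cK_\ell$, then
$\|Th-T\tilde h\|\leq Cb^{-\gamma}\|h-\tilde h\|$.
\end{itemize}
\end{proposition}

Part (i) keeps the iteration away from the trivial fixed points, and part (ii)
makes it forget its starting point. The proof of (ii) requires a bound on the
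probability of a tie, which we give first. We will use the following
consequence of~(\ref{eq-sum}) and of the conditional independence of the votes.
If $h\in\cH_\ell$ and $S_r=\sum_{x\in B_r}v_x$, then
\begin{equation} \label{eq-votes}
E^\tau_{B_{r\ell}}\big(r^{-15/8}S_r-\alpha(h)X_{r\ell}\big)^2\leq Cr^{-2\gamma}.
\end{equation}

\begin{lemma} \label{lem-local}
If $h\in\cK_\ell$, then for all $r\geq1$, all $\tau$ and all integers $j$,
\[
P^\tau_{B_{r\ell}}(S_r=j)\leq Cr^{-15/8}, \qquad
\big|P^\tau_{B_{r\ell}}(S_r=j+2)-P^\tau_{B_{r\ell}}(S_r=j)\big|\leq Cr^{-15/4}.
\]
\end{lemma}

\pf{Lemma~\ref{lem-local}}
Let $\varphi(t)=E^\tau_{B_{r\ell}}e^{itS_r}$. The variable $S_r$ has the parity
of $r$, and for $j$ of that parity
$P^\tau_{B_{r\ell}}(S_r=j)=\pi^{-1}\int_{-\pi/2}^{\pi/2}e^{-itj}\varphi(t)\,dt$.
So both bounds follow from
\begin{equation} \label{eq-fourier}
|\varphi(t)|\leq C\exp(-cr^2|t|^{16/15}) \qquad (|t|\leq\pi/2).
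\end{equation}
A bound of this form for the magnetization itself appears in~\cite{cgn2}.

By Lemma~\ref{lem-mag}(i) and (ii), there is $u_0>0$ such that
$|E^{\tau'}_{B_L}e^{iuX_L}|\leq1-cu^2$ for $|u|\leq u_0$, all $\tau'$ and all
large $L$. Choose a constant $\theta>0$ with $\theta\alpha(h)\leq u_0$ for all
$h\in\cH_\ell$. For $0<|t|\leq t_0$, with $t_0$ a small constant, let
$m=\lfloor(\theta/|t|)^{8/15}\rfloor$. Then $u=t\alpha(h)m^{15/8}$ satisfies
$\alpha_0\theta/4\leq|u|\leq u_0$. By~(\ref{eq-votes}), for all $\tau'$,
\[
|E^{\tau'}_{B_{m\ell}}e^{itS_m}|\leq1-cu^2+C\theta m^{-\gamma}\leq1-c_3
\]
for a constant $c_3>0$, provided $t_0$ is small enough to make $m$ large. If
$m>r$, then $r^2|t|^{16/15}\leq\theta^{16/15}$ and~(\ref{eq-fourier}) is
trivial. Otherwise, place in $B_{r\ell}$ a family of $\lfloor r/m\rfloor^2$
disjoint squares of $m\times m$ blocks, and condition on the spins outside
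their interiors. This gives $|\varphi(t)|\leq(1-c_3)^{\lfloor r/m\rfloor^2}$,
and hence~(\ref{eq-fourier}).

For $t_0\leq|t|\leq\pi/2$, condition on all the spins. Since $1-h_x^2\geq v_0$,
we get $|\varphi(t)|\leq(1-v_0\sin^2t)^{r^2/2}\leq e^{-cr^2}$. \done

\pf{Proposition~\ref{prop-contract}}
Fix $\tau$. In this proof $P$ and $E$ refer to $P^\tau_{B_{b\ell}}$ together
with the votes and $\zeta$. We write $S=S_b$, $N=b^2$ and $X=X_{b\ell}$.

(i) By~(\ref{eq-votes}) and~(\ref{eq-zeta}),
$E|b^{-15/8}(S-\zeta)-\alpha(h)X|\leq Cb^{-\gamma}$. So for every
$\varepsilon>0$,
\[
P(\sgn(S-\zeta)\neq\sgn X)\leq P(|X|\leq\varepsilon)
+\frac{Cb^{-\gamma}}{\alpha_0\varepsilon}.
\]
Let $\chi(\tau)=E\sgn X$. By Lemma~\ref{lem-mag}(iii), $\|Th-\chi\|\to0$ as
$b\to\infty$, uniformly in $\ell$, $h$ and $\zeta$. Now (i) follows from
Lemma~\ref{lem-sign}, since $\alpha(\chi)=\alpha(\sgn X)$ and
$|\alpha(Th)-\alpha(\chi)|\leq C\|Th-\chi\|$.

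(ii) Let $\delta=\tilde h-h$. Since $\cK_\ell$ is convex, it is enough to bound
the derivative of $(Tg)(\tau)$ in the direction $\delta$ at each
$g\in\cK_\ell$. So let the votes be those of $g$. Condition on $\zeta$, and let
$k$ be the unique integer with $|k-\zeta|<1$ that has the parity of $N-1$. The
vote at $x$ is decisive exactly when $S-v_x=k$. The mean of $\sgn(S-\zeta)$
given $\sigma$ is multilinear in the means of the votes, so the derivative is
the average over $\zeta$ of
\[
J(\delta)=\sum_{x\in B_b}E\big(\delta_x\,{\bf 1}_{S-v_x=k}\big).
\]
Write $\delta=\kappa g+\delta^\circ$ with $\kappa=\alpha(\delta)/\alpha(g)$.
Then $\alpha(\delta^\circ)=0$ and $|\kappa|+\|\delta^\circ\|\leq C\|\delta\|$.
We bound the two parts separately.

{\it The part that carries the area.\/} Given $\sigma$, the vote $v_x$ has mean
$g_x$ and is independent of $S-v_x$. So we may replace $g_x$ by $v_x$ in
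$J(g)$. Put $p_\pm=P(S=k\pm1)$. There are $(N+S)/2$ plus votes and $(N-S)/2$
minus votes, and therefore
\[
J(g)=\frac{N+k+1}{2}\,p_+-\frac{N-k+1}{2}\,p_-
=\frac{N+1}{2}(p_+-p_-)+\frac k2(p_++p_-).
\]
By Lemma~\ref{lem-local}, $|J(g)|\leq Cb^{-7/4}+C|k|b^{-15/8}$. Its average
over $\zeta$ is at most $Cb^{-7/8}$.

{\it The part with zero area.\/} Let $i_\pm={\bf 1}_{S=k\pm1}$. Then
$2\cdot{\bf 1}_{S-v_x=k}=(i_++i_-)+v_x(i_+-i_-)$. Split $B_b$ into the set
$D_1$ of its first $r=\lfloor b/2\rfloor$ columns and the remaining set $D_2$.
With
\[
Y_j=\sum_{x\in D_j}\delta^\circ_x, \qquad Z_j=\sum_{x\in D_j}\delta^\circ_xv_x,
\]
we have
\[
2J(\delta^\circ)=\sum_{j=1,2}E\big[Y_j(i_++i_-)+Z_j(i_+-i_-)\big].
\]
For each $j$, choose a square of $r\times r$ blocks indexed by the other part.
Condition on the spins outside the interior of this square and on the votes of
all blocks outside it. This determines $Y_j$ and $Z_j$, while $S$ is a constant
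plus a sum to which Lemma~\ref{lem-local} applies. Hence
\[
|J(\delta^\circ)|\leq C\sum_{j=1,2}\big(b^{-15/8}E|Y_j|+b^{-15/4}E|Z_j|\big).
\]
Since $\alpha(\delta^\circ)=0$, (\ref{eq-sum}) gives
$E|Y_j|\leq C\|\delta^\circ\|b^{15/8-\gamma}$. Also
$|Z_j|\leq b^2\|\delta^\circ\|$. Thus
$|J(\delta^\circ)|\leq Cb^{-\gamma}\|\delta\|$, which proves (ii). \done

We now fix $b_0$ so that, for $b\geq b_0$, Proposition~\ref{prop-contract}
holds and the factor in part (ii) is at most $1/2$.
\medskip

\pf{Theorem~\ref{thm-main}}
Since $\alpha(\sigma_0)=1$, Proposition~\ref{prop-contract}(i) gives
$h_n\in\cK_{b^n}$ for all $n\geq1$. Fix $k\geq1$, let $n$ be large, and put
$\ell=b^{n-k}$ and $g=\sgn X_\ell$. By Lemma~\ref{lem-sign},
$\alpha(g)\geq\alpha_0$. So $Tg$ and $h_{n-k+1}$ both lie in $\cK_{b\ell}$, and
they are at distance at most $2$. Applying the contraction $k-1$ times, we get
$\|h_n-T^kg\|\leq2^{2-k}$.

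Let $\nu_\ell$ be the law of the votes of $g$. By Lemma~\ref{lem-consistent}
and~(\ref{eq-corr}), the expectations of $\prod_{x\in D}s_x$ under $\cR^n\mu_c$
and under $\cR^k\nu_\ell$ differ by at most $|D|2^{2-k}$. By
Lemma~\ref{lem-mag}(iii), $\Phi_x$ has no atom at zero. Hence
$\nu_\ell\to\nu$ and $\cR^k\nu_\ell\to\cR^k\nu$ as $n\to\infty$. As $k$ is
arbitrary, every correlation of $\cR^n\mu_c$ is a Cauchy sequence. This proves
convergence to a limit $\mu_*$, as well as (c). By continuity,
$\cR\mu_*=\mu_*$.

Next, put $\alpha_n=\alpha(h_n)\in[\alpha_0,C]$ and $M^{(n)}_x=X_{b^n}(x)$.
By~(\ref{eq-corr}) and~(\ref{eq-pair}), uniformly in $n$,
\[
E(s^{(n)}_0s^{(n)}_x)=\alpha_n^2E(M^{(n)}_0M^{(n)}_x)+O(|x|^{-1/4-\gamma}).
\]
By~(\ref{eq-wu}), for large $|x|$ the expectation on the right converges as
$n\to\infty$ to $C_\sigma|x|^{-1/4}(1+O(|x|^{-1}))$. So (a) holds with any
limit point of $(\alpha_n)$ in place of $\alpha_*$. Since (a) determines
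$\alpha_*$, the sequence $\alpha_n$ converges to some $\alpha_*\geq\alpha_0$.

Finally, the $s^{(n)}_x$ are the votes of the function
$E(s^{(n)}_0\mid\sigma)\in\cH_{b^n}$, whose $\alpha$-value is $\alpha_n$.
Averaging~(\ref{eq-votes}) over $\tau$ gives
\begin{equation} \label{eq-blocksum}
E\Big(r^{-15/8}\sum_{y\in B_r(x)}s^{(n)}_y-\alpha_nX_{rb^n}(x)\Big)^2
\leq Cr^{-2\gamma}.
\end{equation}
Letting $n\to\infty$ and then $r\to\infty$ proves (b). \done

\pf{Theorem~\ref{thm-field}}
By symmetry we may take $\lambda>0$. We first note that, in zero field,
$(s^{(n)},M^{(n)})$ converges jointly in law. Indeed, by~(\ref{eq-blocksum})
with $r=b^k$ and $n-k$ in place of $n$, each $M^{(n)}_x$ is within
$Cb^{-\gamma k}$ in $L_2$ of
$\alpha_{n-k}^{-1}b^{-15k/8}\sum_{y\in B_{b^k}(x)}s^{(n-k)}_y$. For fixed $k$
the pair $(s^{(n-k)},s^{(n)})$ converges in law, by Theorem~\ref{thm-main}, and
we can then let $k\to\infty$.

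Let $H=\lambda b^{-15n/8}$. Let $P_K$ be $\mu_c$ tilted by $e^{\lambda Y}$,
where $Y=\sum_{x\in\Lambda_K}M^{(n)}_x$. This is the model with field $H$ in
$U_K=\bigcup_{x\in\Lambda_K}B_{b^n}(x)$ and no field elsewhere. Newman's
inequality $Ee^{tY}\leq\exp(t^2EY^2/2)$~\cite{newman} shows that the weights
are uniformly integrable in $n$. So for fixed $K$, the law of $s^{(n)}$ under
$P_K$ converges as $n\to\infty$. For fixed $K$ it is also close to
$\cR^n\mu_c$ when $\lambda$ is small, uniformly in $n$.

To remove the cutoff $K$, let $D\subset\Lambda_j$ and let $F(\sigma)$ be the
conditional probability that $s^{(n)}_x=+1$ for all $x\in D$. This is an
increasing function of the spins in $U_j$. Let $O_K$ be the event that a
circuit of plus spins in $U_K\setminus U_j$ surrounds $U_j$. By FKG, $P_K$ lies
stochastically between $\mu_c$ and $\mu_{c,H}$. Conditioning on the outermost
such circuit gives
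\[
\mu_c(O_K)\,\mu_{c,H}(F)\leq P_K(F)\leq\mu_{c,H}(F).
\]
Apply (F2) in successive annuli, alternating between its two statements. It
shows that the number of distinct FK clusters containing a circuit in
$U_K\setminus U_j$ around $U_j$ tends to infinity in probability as
$K\to\infty$, uniformly in $n$. Their signs are independent, so
$\mu_c(O_K)\to1$, uniformly in $n$. This proves that $\mu_*^\lambda$ exists and
tends to $\mu_*$ as $\lambda\to0$. The formula for $\cR\mu_*^\lambda$ follows
from the continuity of $\cR$ on replacing $n$ by $n+1$.

It remains to show that $\mu_*^\lambda\neq\mu_*$. By~(\ref{eq-pair})
and~(\ref{eq-wu}), we can fix $x\neq0$ with
$\liminf_nE(s^{(n)}_0M^{(n)}_x)>0$. The function $\sinh t-t$ is increasing, so
by FKG and spin flip symmetry the mean of $s^{(n)}_0$ in the field $H$ is at
least
\[
\frac{E\big(s^{(n)}_0\sinh(\lambda M^{(n)}_x)\big)}{E\exp(\lambda M^{(n)}_x)}
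\geq\frac{\lambda E(s^{(n)}_0M^{(n)}_x)}{E\exp(\lambda M^{(n)}_x)} .
\]
This is bounded away from zero as $n\to\infty$, whereas $\mu_*(s_0)=0$. \done

\section{Discussion} \label{sec-discussion}

We have shown that, for large blocks, the majority rule drives the critical
planar Ising model to a nontrivial fixed point. The exponents $1/4$ and $15/8$
are not built into the rule, and yet they are those of the fixed point. On
large scales, the effect of a block spin is described by one number, the
multiple $\alpha$ of the cluster area that it sees. Taking a sign is
insensitive to that number, which is why no spin rescaling has to be tuned. We
close with one extension and three open questions.

{\it Basin of attraction.\/} The proof of Theorem~\ref{thm-main} used nothing
about the initial observable $\sigma_0$ except that
$\alpha(\sigma_0)\geq\alpha_0$. Also, $\nu_\ell\to\nu$ along all integers
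$\ell$, and not just along powers of $b$. So the law of the votes of any
$h\in\cH_\ell$ with $\alpha(h)\geq\alpha_0$ is attracted to the same $\mu_*$,
whatever the value of $\ell$. For instance, one may start with one majority step
using blocks of any other large size.

{\it Small blocks.\/} We needed $b$ large to overcome the constants in
Proposition~\ref{prop-contract}. Grouping several $3\times3$ steps into one does
not help directly, because an iterated majority is not the sign of a sum. We
expect Theorem~\ref{thm-main} to hold for all $b\geq2$, but we have not proved
this.

{\it The thermal direction.\/} Estimates like (F1)--(F3) remain valid below the
correlation length~\cite{dm}. This suggests that the same method could produce a
second unstable curve, with multiplier $b$, from temperatures
$T_c+\lambda b^{-n}$. We have not carried this out.

{\it The fixed point Hamiltonian.\/} Our results are about measures. We do not
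know whether $\mu_*$ is a Gibbs measure for a summable interaction. In the
approach of~\cite{efs,hk}, this is a question about the critical model
conditioned on all of its block spins, which the estimates given here do not
address.

\end{document}
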